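\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{{\rm d}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\uG}{\breve{\Gamma}}
\newcommand{\Hato}{H_{\rm at}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{\bf Rayleigh Scattering at Moving Atoms:\\ Asymptotic Completeness without Infrared Cutoff}
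\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A freely moving atom, made of a non-relativistic nucleus and an electron, is coupled to a massless scalar field with an ultraviolet cutoff but {\it no infrared cutoff}. The admissible form factors include all Schwartz functions and those of Nelson's model for a neutral atom. {\it Asymptotic completeness of Rayleigh scattering} is proven at small coupling under Fermi's Golden Rule, for energies at which the atom can neither be ionized nor reach the speed of light. No assumption on the number of emitted photons is made. The result holds at any coupling for which the fiber Hamiltonians have at most one bound state in the energy range considered. With an infrared cutoff it holds at every coupling, with no spectral assumption. The proof combines a compactness property of asymptotic vacua with a Cook estimate that is uniform in the number of soft photons.
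\end{abstract}

\section{Introduction}

An atom with too little energy to break apart should settle in its ground state after giving off finitely many photons. The mathematical form of this statement is asymptotic completeness of Rayleigh scattering. For static nuclei it is a theorem if the bosons are massive or the interaction has an infrared cutoff \cite{DG,FGS2}. For massless bosons without a cutoff it is known for perturbed harmonic oscillators in the dipole approximation \cite{S}, and for weakly coupled spin-boson models \cite{FS,DGK}, where the photon number bound of \cite{DK} is available. For atoms the results are conditional, even if the nucleus is static. G\'erard \cite{Ge} works on subspaces of states with finitely many fast photons. Faupin and Sigal \cite{FS} assume a bound on the photon number, or on a related quantity, that is uniform in time. Griesemer and Ku{\ss}maul \cite{GK} weaken this to a condition on the distribution of the photon number, which is also necessary.

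Translation-invariant models have been treated with an infrared cutoff \cite{FGS3,FGS4}, or with massive bosons below the two-boson threshold \cite{DM}. The work closest to ours is that of Fr\"ohlich, Griesemer and Schlein \cite{FGS4}. They prove asymptotic completeness for an atom with a dynamical nucleus under three restrictions:
\begin{enumerate}
\item[i)] photons below some fixed positive energy do not interact;
\item[ii)] the energy is so low that the atom is slower than one third of the speed of light;
\item[iii)] the coupling is small and Fermi's Golden Rule holds.
\end{enumerate}
We remove i) and ii) together. If i) is kept, we remove ii) and iii).

The model is that of \cite{FGS4}. Let $X$ be the center of mass and $x$ the relative coordinate of the two particles, whose masses are $m_e$ and $m_n$. Put $M=m_e+m_n$ and $m=m_em_n/M$. In units where $\hbar$ and the speed of light equal one, the Hamiltonian is
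\begin{equation}\label{ham}
H_g=-\frac{\Delta_X}{2M}+\Hato+H_f+g\,\phi(e^{-ik\cdot X}F_x),\qquad \Hato=-\frac{\Delta_x}{2m}+V(x),
\end{equation}
where $g\in\R$, $H_f=\dG(|k|)$, $\phi(h)=a(h)+a^*(h)$, and
\[
F_x(k)=e^{-i(m_n/M)k\cdot x}\kappa_e(k)+e^{i(m_e/M)k\cdot x}\kappa_n(k).
\]
We consider energies below a number $\Sigma$ with
\begin{equation}\label{thr}
\Sigma<\Sigma_c(g):=\min\big(\Sigma_{\rm ion},\ \inf\spec H_g+M/2\big),
\end{equation}
where $\Sigma_{\rm ion}$ is the ionization threshold. The term $M/2$ is the kinetic energy of an atom moving at the speed of light. The corresponding term in \cite{FGS4} is $M/18$.

Let $\HH_{\rm das}$ be the space of wave packets of dressed ground states of the atom, and let $a_+^*(h)$ be the asymptotic creation operators. Our main result, Theorem~\ref{thm:AC}, shows that for small $g\neq0$, under Fermi's Golden Rule and without an infrared cutoff, every vector in $\Ran\one(H_g<\Sigma)$ is a limit of linear combinations of the scattering states
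\[
a_+^*(h_1)\cdots a_+^*(h_n)\Phi,\qquad \Phi\in\HH_{\rm das}.
\]
The smallness of $g$ and the Golden Rule are used only to exclude bound states other than a simple ground state.

The proof has three steps. First, we split the vector-valued function $k\mapsto a(k)e^{-itH}\psi$ into an incoming and an outgoing part. The incoming part is controlled by the past. If $\psi$ has no asymptotic photons of energy above $\delta$, the outgoing part above $\delta$ is controlled by the future. Hence the atom and the photons above $\delta$ stay close to a compact set, which does not depend on $\delta$. Second, at late times the softer photons, however many there are, lie many wavelengths away from the atom and move outward, with high probability. Third, a ground state accompanied by such photons is close to a scattering state. The error depends on the total energy of these photons but not on their number.

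Several of the tools are borrowed. Deducing compactness from a splitting into incoming and outgoing parts is the idea of Enss \cite{E} in potential scattering. The radial photon coordinate comes from the extension to negative frequencies of Jak\v{s}i\'c and Pillet \cite{JP}, which was used in scattering theory in \cite{Ge,GK}. The factorizations of Fock space are those of \cite{DG}, and our argument by minimal energy is a variant of the induction in \cite{DG,FGS4}. Pull-through estimates for ground states with a sequence of infrared cutoffs, and cutoffs that decrease with time, go back to Fr\"ohlich \cite{F} and Pizzo \cite{P}. The new estimates are Proposition~\ref{prop:compact}, Lemma~\ref{lm:soft} and Proposition~\ref{prop:cook}.

Section~\ref{sec:model} contains the hypotheses. In Section~\ref{sec:spec} we prove the compactness result and apply it to the spectrum of the fiber Hamiltonians. In Section~\ref{sec:scatt} we construct the wave operator, state the main theorem and prove it. Two appendices collect Fock space identities and standard bounds.

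\section{The Model}\label{sec:model}

Let $\F$ be the bosonic Fock space over $\h=L^2(\R^3,\rd k)$, and let
\[
\K=L^2(\R^3,\rd x)\otimes\F,\qquad \HH=L^2(\R^3,\rd X)\otimes\K .
\]
We write $k=\omega\hat k$ with $|\hat k|=1$, and $\jx=(1+x^2)^{1/2}$. The following two hypotheses are assumed throughout.

\begin{quote}
{\bf Hypothesis (H0):} $V\in L^2_{\rm loc}(\R^3)$ is real, tends to zero at infinity, and is infinitesimally bounded relative to $\Delta$. If $E_0^{\rm at}=\inf\spec\Hato$ is an eigenvalue, it is simple.
\end{quote}

\begin{quote}
{\bf Hypothesis (H1):} $\kappa_e,\kappa_n\in C^\infty(\R^3\setminus\{0\})$, and there is $\nu\in(0,1]$ such that, for all $i,l\ge0$,
\begin{align*}
|\partial_\omega^i\kappa_e|+|\partial_\omega^i\kappa_n|&\le C_{i,l}\,\omega^{-1/2-i}\langle\omega\rangle^{-l},\\
|\partial_\omega^i(\kappa_e+\kappa_n)|&\le C_{i,l}\,\omega^{\nu-1/2-i}\langle\omega\rangle^{-l}.
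\end{align*}
\end{quote}

\emph{Remark.} The Coulomb potential satisfies (H0). All Schwartz functions satisfy (H1) with $\nu=1/2$; in \cite{FGS4} they must in addition vanish near $k=0$. Nelson's model of a neutral atom, $\kappa_e=-\kappa_n=|k|^{-1/2}\hat\rho(k)$ with $\hat\rho$ a Schwartz function, satisfies (H1) with $\nu=1$.

\medskip
From (H1) and $|e^{is}-1|\le|s|$ we obtain
\begin{equation}\label{symbol}
\sup_x|F_x(k)|\le C_n\,\omega^{-1/2}\langle\omega\rangle^{-n},\qquad
|\partial_\omega^iF_x(k)|\le C_{i,n}\,\jx^{i+1}\omega^{\nu-1/2-i}\langle\omega\rangle^{-n}.
\end{equation}
The ionization threshold is
\[
\Sigma_{\rm ion}=\lim_{R\to\infty}\inf\big\{\langle\Psi,H_g\Psi\rangle:\ \Psi\in D(H_g),\ \|\Psi\|=1,\ \Psi=0\text{ for }|x|<R\big\}.
\]
Let $P_f=\dG(k)$. Diagonalizing the total momentum $\Pi=-i\nabla_X+P_f$ identifies $\HH$ with $L^2(\R^3,\rd\Pi;\K)$, and $H_g$ with the direct integral of
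\[
H_g(\Pi)=\frac{(\Pi-P_f)^2}{2M}+\Hato+H_f+g\,\phi(F_x).
\]
In this representation $X=i\nabla_\Pi$, and
\begin{equation}\label{afiber}
(a(h)\Psi)(q)=\int\rd k\,\overline{h(k)}\,a(k)\Psi(q+k).
\end{equation}

Infrared cutoffs will serve as a tool. Fix a smooth $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$, such that $(1-\theta^2)^{1/2}$ is smooth. Put
\[
\theta_\sigma(\omega)=\theta(\omega/\sigma),\qquad\theta_0=\one(\omega>0),\qquad\bar\theta_\sigma=(1-\theta_\sigma^2)^{1/2}.
\]
Let $H_{g,\sigma}(q)$ be $H_g(q)$ with $F_x$ replaced by $\theta_\sigma F_x$. This form factor obeys \eqref{symbol} uniformly in $\sigma$. By \eqref{field}, the operators $H_{g,\sigma}(q)$ are self-adjoint on a common domain, and they are norm-resolvent continuous in $(q,g,\sigma)$, including at $\sigma=0$.

\section{The Spectrum of $H_g(\Pi)$}\label{sec:spec}

\subsection{Bounds below the Threshold}\label{sec:bounds}

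Fix $g_0$ and $\Sigma<\Sigma_1<\Sigma_c(g_0)$. Choose $E_-$ with
$\Sigma_1-M/2<E_-<\min(\Sigma_1,\inf\spec H_{g_0})$, and set
\[
\beta=\frac12+\frac{\Sigma_1-E_-}{M}<1,\qquad c=\frac{1-\beta}{8}.
\]
By \eqref{field}, as $(g,\sigma)\to(g_0,0)$,
\begin{equation}\label{close}
\pm\big(H_{g,\sigma}(q)-H_{g_0}(q)\big)\le o(1)\,\big(H_{g_0}(q)-E_-+1\big)
\end{equation}
uniformly in $q$. Until the end of Section~\ref{sec:compact}, $(g,\sigma)$ ranges over a small compact neighborhood of $(g_0,0)$ in $\R\times[0,1]$, on which $H_{g,\sigma}(q)\ge E_-$. All constants are uniform in $(q,g,\sigma)$. We abbreviate
\[
H=H(q)=H_{g,\sigma}(q),\quad E(q)=\inf\spec H(q),\quad \chi_\Sigma=\one(H<\Sigma),\quad \psi_t=e^{-itH}\psi,
\]
and we write $F_x$ for $\theta_\sigma F_x$.

\begin{lemma}\label{lm:basic}
\begin{itemize}
\item[i)] For every unit vector $\hat k$,
\begin{equation}\label{vel}
\pm\,\hat k\cdot\frac{q-P_f}{M}\le\frac12+\frac{H(q)-E_-}{M}.
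\end{equation}
The function $\min(E(q),\Sigma_1)$ is Lipschitz with constant $\beta$, and $\{q:E(q)\le\Sigma_1\}$ is bounded.
\item[ii)] $\|\jx^n(H_f+1)^n\one(H\le\Sigma_1)\|\le C_n$ for all $n$.
\end{itemize}
\end{lemma}

\begin{proof}
Expanding the square in $H(q\mp M\hat k)\ge E_-$ gives \eqref{vel}. If $E(q)<\Sigma_1$, we use a minimizing sequence for $H(q)$ as trial vectors and find $E(q+k)\le E(q)+\beta|k|+k^2/2M$. Thus $\min(E,\Sigma_1)$ satisfies the same inequality for all $q$, and subdividing the segment from $q$ to $q+k$ removes the quadratic term. Boundedness follows from $H(q)\ge(q-P_f)^2/2M+|P_f|/2-C\ge|q|/2-C'$. Part ii) is proven in Appendix~\ref{app:B}.
\end{proof}

Fix $f_0,f\in C_0^\infty((-\infty,\Sigma_1);[0,1])$ with $f_0=1$ on $[E_-,\Sigma]$ and $f=1$ on $[E_-,\max\supp f_0]$.

\subsection{Incoming and Outgoing Photons}

The map $h\mapsto\one(\omega>0)\,\omega\,h(\omega\hat k)$ identifies $\h$ with a subspace of $\hat\h=L^2(\R\times S^2)$. On $\hat\h$ let $r=i\partial_\omega$, so that $e^{it\omega}re^{-it\omega}=r+t$. A photon is outgoing if $r>0$ and incoming if $r<0$. On $\hat\h\otimes\K$ we define
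\[
\sH=\text{multiplication by }H(q-\omega\hat k),\qquad L=\sH+\omega,\qquad\sff=f(\sH).
\]
The operator $L$ describes the interacting system together with one free photon.

\begin{prop}\label{prop:prop}
For all $n$, $t\ge0$ and $\rho\in\R$,
\begin{equation}\label{prop}
\big\|\one(r\le\rho+2ct)\,e^{-itL}\sff\,\one(r\ge\rho)\big\|\le C_n\langle t\rangle^{-n}.
\end{equation}
The same bound holds on $L^2(\R;\K)$ for each fixed $\hat k$.
\end{prop}

\begin{proof}
Fix $\hat k$ and let $t$ be large. Since $e^{-it\omega}$ raises $r$ by $t$, we must bound the part of $e^{-it\sH}\sff$ that lowers $r$ by $(\beta+6c)t$ or more. Put $\tau=n\log t/(cM)$ and $\alpha_0=M\tau/t$, and write
\[
e^{-it(\sH-E_-)}\sff=f_\tau(\sH)\,T,\qquad f_\tau(s)=f(s)e^{\tau(s-E_-)},\quad T=e^{-(\tau+it)(\sH-E_-)}.
\]
Then $\|T\|\le1$ and $\|f_\tau(\sH)\|\le e^{M\tau(\beta-1/2)}$.

We treat $T$ by an argument of Combes--Thomas type. With $v=(q-\omega\hat k-P_f)/M$,
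\[
H(q-(\omega+i\alpha)\hat k)=H(q-\omega\hat k)-i\alpha\,\hat k\cdot v-\alpha^2/2M.
\]
Since $v$ is infinitesimally bounded relative to $H(q-\omega\hat k)$, the function $T(\omega)$ is entire. For $|\alpha|\le\alpha_0$, \eqref{vel} gives
\[
\tau\big(H(q-\omega\hat k)-E_-\big)+t\alpha\,\hat k\cdot v-\frac{\tau\alpha^2}{2M}\ \ge\ -\frac{M\tau}{2}-1.
\]
The left side is minus the real part of the exponent in $T(\omega+i\alpha)$. Hence
$\|e^{-\alpha_0r}Te^{\alpha_0r}\|\le e^{M\tau/2+1}$, and
\[
\|f_\tau(\sH)\|\,\big\|\one(r\le\rho-(\beta+c)t)\,T\,\one(r\ge\rho)\big\|\le e^{1-cM\tau}=e\,t^{-n}.
\]
In the remaining contribution, $f_\tau(\sH)$ lowers $r$ by at least $5ct$. The Helffer--Sj\"ostrand formula gives $\|\partial_\omega^jf_\tau(\sH)\|\le C_je^{M\tau}=C_jt^{n/c}$ for every $j$. By Lemma~\ref{lm:local} this contribution is $O(t^{n/c-j})$, and we take $j$ large.
\end{proof}

By \eqref{prop} and its adjoint, for every $\rho$,
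\begin{equation}\label{strong}
\one(r\le\rho+ct)\,e^{-itL}\sff\to0,\qquad\one(r\ge\rho)\,e^{itL}\sff\to0\qquad\text{strongly as }t\to+\infty.
\end{equation}
In particular $e^{itL}\sff\to0$ weakly as $t\to\pm\infty$.

We regard $a$ and $F$ as maps from $\K$ to $\h\otimes\K$, with $(a\psi)(k)=a(k)\psi$ and $(F\psi)(k)=F_x(k)\psi$. Let
\[
G_s=e^{isL}\sff\,F\chi_\Sigma.
\]

\begin{lemma}\label{lm:G}
If $b(\omega)$ satisfies $|b^{(i)}|\le C\omega^{-i}$ for $\omega>0$ and $i\le3$, then for $s\ge0$
\[
\|\one(r\ge-cs)\,b\,G_s\|+\|\one(r\le cs)\,b\,G_{-s}\|\le C'\langle s\rangle^{-1-\nu}.
\]
\end{lemma}

\begin{proof}
By \eqref{prop} with $\rho=-cs$, and its adjoint, it suffices to bound $\one(|r|>cs)bF\chi_\Sigma$ for $s\ge1$. By \eqref{symbol} and Lemma~\ref{lm:basic},
\[
\|(1-\theta_{1/s})bF\chi_\Sigma\|\le Cs^{-1-\nu},\qquad
\|r^3\theta_{1/s}bF\chi_\Sigma\|^2\le C\int_{1/s}^\infty\omega^{2\nu-5}\rd\omega\le Cs^{4-2\nu}.
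\]
The claim follows.
\end{proof}

The pull-through formula reads $aH=La+gF$. For $u\in C_0^\infty(\R)$, write the Helffer--Sj\"ostrand formula as $u(H)=\int\rd\mu_u(z)(H-z)^{-1}$. Then
\begin{equation}\label{HS}
a\,u(H)-u(L)\,a=-g\int\rd\mu_u(z)\,(L-z)^{-1}F(H-z)^{-1}
\end{equation}
is bounded. Thus $u(H)$ preserves $D(N^{1/2})$, and $D(N^{1/2})\cap\Ran\chi_\Sigma$ is dense in $\Ran\chi_\Sigma$. For $\omega>0$ we have $(1-\sff)f_0(L)=0$. Therefore
\begin{equation}\label{B}
B:=(1-\sff)\,a\chi_\Sigma=(1-\sff)\big(af_0(H)-f_0(L)a\big)\chi_\Sigma,\qquad
\|B(k)\|\le C_n\,\omega^{\nu-1/2}\langle\omega\rangle^{-n}.
\end{equation}
For $\psi\in\Ran\chi_\Sigma$ the pull-through formula also gives
\begin{equation}\label{At}
A_t\psi:=\sff\,e^{itL}a\,\psi_t=\sff\,a\psi-ig\int_0^tG_s\psi_s\,\rd s.
\end{equation}
This holds in $L^2(\{|k|>\delta\};\K)$ for every $\delta>0$, and in $\h\otimes\K$ if $\psi\in D(N^{1/2})$. Equivalently,
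\begin{equation}\label{in}
a\psi_T=B\psi_T+e^{-iTL}\sff\,a\psi-ig\int_0^TG_{-s}\psi_{T-s}\,\rd s.
\end{equation}

For $\delta>0$, the vector $\theta_\delta A_t\psi$ is bounded in $t$. By Lemma~\ref{lm:G}, $\one(r\ge\rho)\theta_\delta A_t\psi$ converges as $t\to+\infty$, for every $\rho$. Hence $A_t\psi$ has a weak limit $A_+\psi$ on each set $\{|k|>\delta\}$, and
\begin{equation}\label{inter}
A_+e^{-isH}=e^{-isL}A_+.
\end{equation}

\begin{quote}
{\bf Definition.} Let $\delta\ge0$. A vector $\psi\in\Ran\chi_\Sigma$ is a {\it $\delta$-vacuum} if $A_+\psi$ vanishes for $|k|>\delta$. A $0$-vacuum is called an {\it asymptotic vacuum}.
\end{quote}

If $\psi$ is a $\delta$-vacuum, so is $\psi_T$. For $\delta>0$ we apply \eqref{At} to $\psi_T$, let $t\to\infty$, and obtain
\begin{equation}\label{out}
\one(r>0)\theta_\delta\,a\psi_T=\one(r>0)\theta_\delta B\psi_T+ig\int_0^\infty\one(r>0)\theta_\delta G_s\psi_{T+s}\,\rd s.
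\end{equation}

\subsection{Compactness of Asymptotic Vacua}\label{sec:compact}

Let $\tilde\K=\K\otimes\F$, and let $\uG_\delta:\K\to\tilde\K$ be the second quantization of the isometry $h\mapsto(\theta_\delta h,\bar\theta_\delta h)$. It moves the soft photons into the second factor. In particular $\uG_0\psi=\psi\otimes\Omega$.

\begin{prop}\label{prop:compact}
For every $\eta>0$ there is a compact operator $K$ on $\K$, independent of $(q,g,\sigma)$ and of $\delta\in[0,1]$, such that every $\delta$-vacuum $\psi$ satisfies
\[
\limsup_{T\to\infty}\|(1-K\otimes1)\uG_\delta\psi_T\|\le\eta\|\psi\|.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lm:basic} we may restrict $q$ to a compact set. Choose finite-rank orthogonal projections $\pi_j^\pm$ on $\hat\h$ that increase to $\one(\pm r>0)$. Put $\bar\pi_j^\pm=\one(\pm r>0)-\pi_j^\pm$ and $\pi_j=\pi_j^++\pi_j^-$.

\medskip\noindent{\it Step 1.} With the supremum taken over $q,g,\sigma,\delta$ and both signs,
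\[
\eps_j:=\sup\Big(\|\bar\pi_j^\pm\theta_\delta B\|+|g|\int_0^\infty\|\bar\pi_j^\pm\theta_\delta G_{\pm s}\|\,\rd s\Big)\to0.
\]
Indeed, an element $Y$ of the Bochner space $L^2(\R^3;\mathcal B(\K))$ defines an operator from $\K$ to $\h\otimes\K$. Approximating $Y$ by simple functions shows that $\|\bar\pi_j^\pm Y\|\to0$, uniformly for $Y$ in compact sets. For fixed $s$, the function
\[
Y(k)=\theta_\delta\,e^{is(H(q-k)+|k|)}f(H(q-k))\,F_x(k)\jx^{-1}
\]
is jointly norm continuous in $k\ne0$ and $(q,g,\sigma,\delta)$, and it is dominated by a fixed $L^2$ function. So these $Y$ form a compact set. Since $\theta_\delta G_s=Y\jx\chi_\Sigma$, we get $\sup\|\bar\pi_j^\pm\theta_\delta G_{\pm s}\|\to0$ for each $s$. Lemma~\ref{lm:G} provides an integrable majorant. The term with $B$ is treated in the same way, using \eqref{HS}, \eqref{B} and dominated convergence in $z$.

\medskip\noindent{\it Step 2.} Regard the first Fock space in $\tilde\K$ as a subspace of the Fock space over $\hat\h$, and let $\Gamma(\cdot)$ act there. By \eqref{A2},
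\[
d_\pm(T):=\|(1-\Gamma(1-\bar\pi_j^\pm))\uG_\delta\psi_T\|\le\|\bar\pi_j^\pm\theta_\delta\,a\psi_T\|.
\]
For $\psi\in D(N^{1/2})\cap\Ran\chi_\Sigma$, \eqref{in} and \eqref{strong} give $\limsup_Td_-(T)\le\eps_j\|\psi\|$. As $d_-$ involves only contractions, this extends to all $\psi\in\Ran\chi_\Sigma$. For a $\delta$-vacuum with $\delta>0$, \eqref{out} gives $d_+(T)\le\eps_j\|\psi\|$ for every $T$. For $\delta=0$ the same bound follows by letting $\delta\downarrow0$ at fixed $T$. The projections $\Gamma(1-\bar\pi_j^\pm)$ have product $\Gamma(\pi_j)$, so
\[
\limsup_{T\to\infty}\|(1-\Gamma(\pi_j))\uG_\delta\psi_T\|\le2\eps_j\|\psi\|.
\]

\medskip\noindent{\it Step 3.} The expectation of $-\Delta_x+x^2+H_f$ in $\uG_\delta\psi_T$ is at most $C\|\psi\|^2$. Since $\theta_0$ is the projection of $\hat\h$ onto $\h$, the assertion holds with
\[
K=\one(-\Delta_x+x^2\le\Lambda)\otimes\Gamma(\theta_0\pi_j)\one(H_f\le\Lambda)
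\]
for large $j$ and $\Lambda$. The operator $\theta_0\pi_je^{-\omega}$ on $\h$ has finite rank. Its norm is therefore attained, and so it is less than one. Hence $\Gamma(\theta_0\pi_j)e^{-H_f}$ is compact, and so is $K$.
\end{proof}

\begin{corollary}\label{cor:vac}
\begin{itemize}
\item[i)] The normalized eigenvectors of all the operators $H_{g,\sigma}(q)$ with eigenvalues below $\Sigma$ form a relatively compact subset of $\K$.
\item[ii)] The asymptotic vacua of $H(q)$ are exactly the linear combinations of its eigenvectors with eigenvalues below $\Sigma$.
\end{itemize}
\end{corollary}

\begin{proof}
If $H\psi=\lambda\psi$ with $\lambda<\Sigma$, then for $\delta>0$
\begin{equation}\label{eig}
\theta_\delta A_t\psi=e^{it(L-\lambda)}\sff\,\theta_\delta a\psi\to0\qquad\text{weakly as }t\to\pm\infty.
\end{equation}
So $\psi$ is an asymptotic vacuum, and $\|(1-K)\psi\|\le\eta\|\psi\|$. This proves i). In particular each $H(q)$ has only finitely many independent eigenvectors below $\Sigma$.

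Conversely, let $\psi$ be an asymptotic vacuum, with component $\psi^c$ in the continuous subspace. Then
\[
\|\psi^c\|^2=\langle\psi^c_T,\psi_T\rangle\le\big(\|K^*\psi_T^c\|+\|(1-K)\psi_T\|\big)\|\psi\|.
\]
By the RAGE theorem the first term tends to zero in the time average. Thus $\|\psi^c\|^2\le\eta\|\psi\|^2$ for every $\eta>0$.
\end{proof}

\subsection{Dressed Atom States}

We now fix $g=g_0$. We write $H_\sigma(q)=H_{g,\sigma}(q)$ and $E_\sigma(q)=\inf\spec H_\sigma(q)$. The symbols $H(q)$, $E(q)$ and $F_x$ refer again to $\sigma=0$.

\begin{quote}
{\bf Hypothesis (H2):} For every $\Pi$, the eigenvectors of $H_g(\Pi)$ with eigenvalues below $\Sigma$ span a space of dimension at most one.
\end{quote}

\begin{prop}\label{prop:gs}
Assume (H2), and let $\mathcal Q$ be a compact subset of $\{q:E(q)<\Sigma\}$. For $q\in\mathcal Q$ and small $\sigma>0$, $H_\sigma(q)$ has a normalized ground state $\gamma_\sigma(q)$. Let $P_\sigma(q)$ be the projection onto it. Uniformly on $\mathcal Q$:
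\begin{itemize}
\item[i)] $E_\sigma$ and $P_\sigma$ are smooth, $|\nabla E_\sigma|\le\beta$, and for $\alpha\ne0$
\[
|\partial^\alpha E_\sigma|\le C_\alpha\sigma^{1-|\alpha|},\qquad\|\partial^\alpha P_\sigma\|\le C_\alpha\sigma^{-|\alpha|}.
\]
\item[ii)] $a(k)\gamma_\sigma=0$ for $|k|<\sigma$, and $\|\partial_\omega^ia(k)\gamma_\sigma\|\le C_{i,n}\,\omega^{\nu-3/2-i}\langle\omega\rangle^{-n}$.
\item[iii)] $E(q)$ is a simple eigenvalue of $H(q)$. Its eigenprojection $P(q)$ is norm continuous, and
\[
|E_\sigma(q)-E(q)|\le C\sigma^{1+\nu},\qquad\|P_\sigma(q)-P(q)\|\le C\sigma^\nu.
\]
\end{itemize}
\end{prop}

\begin{proof}
We work on a compact neighborhood of $\mathcal Q$, on which $E_\sigma+c\sigma<\Sigma$ for small $\sigma$. The space $\K_\sigma$ of vectors with no photons in $\{|k|<\sigma\}$ reduces $H_\sigma(q)$. Let $E'_\sigma(q)$ be the bottom of the spectrum on $\K_\sigma$. The proof of Lemma~\ref{lm:basic} shows that $\min(E'_\sigma,\Sigma_1)$ is $\beta$-Lipschitz. In the presence of soft photons $k_1,\dots,k_n$, the energy is at least
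\[
E'_\sigma\big(q-\textstyle\sum k_i\big)+\sum|k_i|\ge\min(E'_\sigma(q),\Sigma_1).
\]
Hence $E'_\sigma(q)=E_\sigma(q)$. Lemma~\ref{lm:basic} also gives
\begin{equation}\label{gap}
H_\sigma(q-k)+|k|\ge E_\sigma(q)+(1-\beta)|k|.
\end{equation}
By \eqref{inter} and \eqref{gap}, every vector in $\K_\sigma$ with energy at most $E_\sigma(q)+c\sigma$ is an asymptotic vacuum. By Corollary~\ref{cor:vac} ii), this nonzero spectral subspace is spanned by eigenvectors. It is one-dimensional for small $\sigma$. Otherwise, along a sequence $\sigma\to0$, $q\to q_*$, Corollary~\ref{cor:vac} i) and norm-resolvent continuity would produce two orthonormal ground states of $H(q_*)$, contrary to (H2).

Thus $E_\sigma(q)$ is a simple eigenvalue on $\K_\sigma$ with a gap of at least $c\sigma$. By analytic perturbation theory, $E_\sigma$ and $P_\sigma$ extend to a complex ball around $q$ whose radius is proportional to $\sigma$. On this ball $P_\sigma$ is bounded and $E_\sigma$ varies by $O(\sigma)$. Cauchy's estimates and Lemma~\ref{lm:basic} give i).

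The pull-through formula gives
\[
a(k)\gamma_\sigma=-g\big(H_\sigma(q-k)+|k|-E_\sigma(q)\big)^{-1}\theta_\sigma F_x(k)\gamma_\sigma.
\]
By \eqref{gap}, the resolvent and its product with $q-k-P_f$ have norm at most $C(1+1/\omega)$. Differentiating and using \eqref{symbol} and Lemma~\ref{lm:basic}, we obtain ii).

For $|b(\omega)|\le\one(\omega\le2\sigma)$ and $\gamma\in\{\gamma_\sigma,\gamma_{\sigma/2}\}$, ii) and \eqref{symbol} imply
\begin{equation}\label{softgs}
\|bF\gamma\|+\|a(bF_x)\gamma\|\le C\sigma^{1+\nu}+C\int_{|k|\le2\sigma}\omega^{-1/2}\omega^{\nu-3/2}\,\rd k\le C\sigma^{1+\nu}.
\end{equation}
By \eqref{field}, $\|(H_\sigma-H_{\sigma/2})\gamma\|\le C\sigma^{1+\nu}$. The variational principle gives $|E_\sigma-E_{\sigma/2}|\le C\sigma^{1+\nu}$. The gap on $\K_{\sigma/2}\ni\gamma_\sigma$ then gives $\|P_\sigma-P_{\sigma/2}\|\le C\sigma^\nu$. So $P_{2^{-j}\sigma}$ converges uniformly to the projection onto a ground state of $H(q)$, which is unique by (H2). This proves iii).
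\end{proof}

\subsection{The Fermi Golden Rule}

\begin{quote}
{\bf Hypothesis (H3):} Let $\Hato\ph=e\ph$ with $\ph\ne0$ and $e>E_0^{\rm at}$, and let $e+q^2/2M\le\Sigma$. Then there are an eigenvector $\ph'$ of $\Hato$, with eigenvalue $e'<e$, and $k\ne0$ such that
\[
e'+\frac{(q-k)^2}{2M}+|k|=e+\frac{q^2}{2M}\qquad\text{and}\qquad\langle\ph',F_x(k)\ph\rangle\ne0.
\]
\end{quote}

This says that the Golden Rule matrices of the excited levels are positive definite. It is the condition used in \cite{FGS4}, with the endpoint $\Sigma$ included. It is vacuous if $\Sigma$ lies below the first excited level.

\begin{prop}\label{prop:fgr}
Let $\Sigma<\min(0,E_0^{\rm at}+M/2)$ and assume (H3). Then $\Sigma<\Sigma_c(g)$ and (H2) hold for all sufficiently small $g\ne0$.
\end{prop}

\begin{proof}
We have $\Sigma_c(0)=\min(0,E_0^{\rm at}+M/2)$, so the first claim follows from \eqref{close}. We apply Sections~\ref{sec:bounds}--\ref{sec:compact} with $g_0=0$.

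Suppose (H2) fails at momenta $q_l$ for a sequence $g_l\to0$, $g_l\ne0$. By Corollary~\ref{cor:vac} we may assume that $q_l\to q$, and that two orthonormal eigenvectors converge to eigenvectors of $H_{g=0}(q)$ with eigenvalues at most $\Sigma$. For such a limit $\psi$, the vector $\theta_\delta a\psi$ lies in an eigenspace of $L$ on which $\sff=1$. It vanishes by \eqref{strong}, so $\psi=\ph\otimes\Omega$ with $\Hato\ph=e\ph$. By (H0), one of the two limits has $e>E_0^{\rm at}$. Let $\psi^{(l)}$ be the corresponding sequence, with eigenvalues $\lambda_l\to e+q^2/2M\le\Sigma$.

Take $\ph'$ from (H3), and let $u=h\otimes\ph'\otimes\Omega$ with $h\in C_0^\infty(\R^3\setminus\{0\})$. From \eqref{At}, \eqref{eig} and $g_l\ne0$,
\[
\int_\R e^{-is\lambda_l}\langle u,G_s^{(l)}\psi^{(l)}\rangle\,\rd s=0.
\]
Since $u$ decays rapidly in $r$, Lemma~\ref{lm:G} bounds the integrand by $C\langle s\rangle^{-1-\nu}$, uniformly in $l$. In the limit,
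\[
\int_\R\rd s\int\rd k\,\overline{h(k)}\,e^{isD(k)}f\Big(e'+\frac{(q-k)^2}{2M}\Big)\langle\ph',F_x(k)\ph\rangle=0,
\]
where $D(k)=e'+(q-k)^2/2M+|k|-e-q^2/2M$. We have $|q|<M$, so $\partial_\omega D>0$, and the $s$-integral gives $2\pi\delta(D(k))$. The factor $f$ equals one on $\{D=0\}$. As $h$ is arbitrary, $\langle\ph',F_x(k)\ph\rangle=0$ on $\{D=0\}$. This contradicts (H3).
\end{proof}

\section{Scattering Theory}\label{sec:scatt}

In this section $g$ and $\Sigma<\Sigma_c(g)$ are fixed, and $H$ denotes $H_g$ or one of its fibers. Capital Greek letters denote vectors in $\HH$ or $\HH\otimes\F$.

\subsection{The Wave Operator}

Let $\HH_{\rm b}$ be the space of $\Psi\in\HH$ such that, for almost every $\Pi$, $\Psi(\Pi)$ is a linear combination of eigenvectors of $H(\Pi)$ with eigenvalues below $\Sigma$. Under (H2), Proposition~\ref{prop:gs} shows that $\HH_{\rm b}$ equals
\[
\HH_{\rm das}=\int^\oplus_{\{E(\Pi)<\Sigma\}}\Ran P(\Pi)\,\rd\Pi.
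\]
Put
\[
\tilde H=H\otimes1+1\otimes H_f,\qquad\tilde\HH_\Sigma=\one(\tilde H<\Sigma)(\HH_{\rm b}\otimes\F).
\]
Let $\h_0$ consist of the $h\in\h$ with compact support in $\R^3\setminus\{0\}$. For $h\in\h_0$, let $\omega_-(h)$ and $\omega_+(h)$ be the minimum and maximum of $|k|$ on $\supp h$, and let $h_t=e^{-it|k|}h$. We call
\[
\Xi=\Phi\otimes a^*(h_1)\cdots a^*(h_n)\Omega,\qquad h_i\in\h_0,
\]
{\it admissible} if $\Phi\in\HH_{\rm b}$ has energy at most $\lambda$ and $\lambda+\sum\omega_+(h_i)<\Sigma$. Cutting all energies into short intervals shows that admissible vectors are total in $\tilde\HH_\Sigma$.

The next theorem is proven in \cite{FGS4} for small $g$ and smooth form factors. We include a proof that covers our hypotheses.

\begin{theorem}[Existence of the wave operator]\label{thm:wave}
Let $h\in\h_0$ and $\Psi\in\Ran\one(H<\Sigma)$.
\begin{itemize}
\item[i)] The limits $a_+^\sharp(h)\Psi=\lim_{t\to\infty}e^{itH}a^\sharp(h_t)e^{-itH}\Psi$ exist. If $\Psi$ has energy at most $\lambda$, then $a_+^*(h)\Psi$ has energy at most $\lambda+\omega_+(h)$, and $a_+(h)\Psi$ has energy at most $\lambda-\omega_-(h)$.
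\item[ii)] Let $\delta\ge0$. Then $a_+(h)\Psi=0$ for all $h\in\h_0$ with $\omega_-(h)>\delta$ if and only if $\Psi(\Pi)$ is a $\delta$-vacuum for almost every $\Pi$. In particular, all $a_+(h)$ annihilate $\Psi$ if and only if $\Psi\in\HH_{\rm b}$.
\item[iii)] For admissible $\Xi$,
\[
\Omega_+\Xi:=a_+^*(h_1)\cdots a_+^*(h_n)\Phi=\lim_{t\to\infty}e^{itH}a^*(h_{1,t})\cdots a^*(h_{n,t})e^{-itH}\Phi.
\]
This defines an isometry $\Omega_+:\tilde\HH_\Sigma\to\Ran\one(H<\Sigma)$ with $e^{-itH}\Omega_+=\Omega_+e^{-it\tilde H}$.
\item[iv)] If $\Psi\in\Ran\Omega_+$ has energy at most $\lambda$ and $\lambda+\omega_+(h)<\Sigma$, then $a_+^*(h)\Psi\in\Ran\Omega_+$.
\end{itemize}
\end{theorem}

\begin{proof}
i) By \eqref{field} it suffices to prove convergence for smooth $h$ and for vectors $\Psi=f(H)\Psi'$, where $\Psi'$ has bounded support in $X$. The time derivative has norm $|g|\,\|\langle h_t,e^{-ik\cdot X}F_x\rangle\Psi_t\|$. Two integrations by parts in $\omega$ give
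\[
|\langle h_t,e^{-ik\cdot X}F_x\rangle|\le C\jx^3\int_{S^2}\rd\hat k\,\langle t-\hat k\cdot X\rangle^{-2}.
\]
On each line $\Pi=q-\omega\hat k$ we have $\hat k\cdot X=-r$. Proposition~\ref{prop:prop} therefore gives $\|\one(\hat k\cdot X\ge(1-c)t)\Psi_t\|=O(t^{-n})$, uniformly in $\hat k$. By Lemma~\ref{lm:basic} ii) and the Cauchy--Schwarz inequality, the derivative is $O(t^{-2})$. The energy bounds follow by Fourier transformation in $s$ of $e^{-isH}a_+^\sharp(h)\Psi=a_+^\sharp(h_s)e^{-isH}\Psi$.

ii) By \eqref{afiber} and dominated convergence, for $\Phi\in\HH$,
\[
\langle\Phi,f(H)a_+(h)\Psi\rangle=\int\rd\Pi\int\rd k\,\overline{h(k)}\,\big\langle\Phi(\Pi-k),(A_+\Psi(\Pi))(k)\big\rangle.
\]
By i), the factor $f(H)$ can be dropped. The functions $h(k)\Phi(\Pi-k)$ with $\omega_-(h)>\delta$ are total in $L^2(\R^3\times\{|k|>\delta\};\K)$. This proves the first claim. The second follows from Corollary~\ref{cor:vac}.

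iii) We use induction on $n$. Let $\Psi'=a_+^*(h_2)\cdots a_+^*(h_n)\Phi$ and $u_t=a^*(h_{2,t})\cdots a^*(h_{n,t})\Phi_t-\Psi'_t$. Then $u_t\to0$, and $(H_f+1)u_t$ is bounded by Lemma~\ref{lm:basic} ii). So $a^*(h_{1,t})u_t\to0$, and the limit formula follows from i). To compute scalar products, normal order at finite $t$. By ii) and Lemma~\ref{lm:basic} ii), only the fully contracted terms survive the limit. This gives the isometry. The intertwining relation follows from the limit formula.

iv) $\Omega_+^{-1}\Psi$ has energy at most $\lambda$. It is therefore a limit of combinations of vectors that are admissible with $\Sigma-\omega_+(h)$ in place of $\Sigma$. Apply iii) and the boundedness of $a_+^*(h)\one(H<\Sigma)$.
\end{proof}

\begin{theorem}[Asymptotic completeness]\label{thm:AC}
Assume (H0) and (H1). Then
\[
\Ran\Omega_+=\Ran\one(H_g<\Sigma)
\]
in each of the following cases.
\begin{itemize}
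\item[a)] $\Sigma<\min(0,E_0^{\rm at}+M/2)$, the Golden Rule (H3) holds, and $g\ne0$ is sufficiently small.
\item[b)] $g$ is arbitrary, $\Sigma<\Sigma_c(g)$, and (H2) holds.
\item[c)] $g$ is arbitrary, $\Sigma<\Sigma_c(g)$, and $\kappa_e,\kappa_n$ vanish near $k=0$.
\end{itemize}
In cases a) and b), $\HH_{\rm b}=\HH_{\rm das}$.
\end{theorem}

\emph{Remarks.}
\begin{itemize}
\item[1)] Case a) follows from b) and Proposition~\ref{prop:fgr}.
\item[2)] Time reversal replaces $\kappa(k)$ by $\overline{\kappa(-k)}$ and preserves the hypotheses of b) and c). So the incoming wave operator $\Omega_-$ is complete as well, and $\Omega_+^*\Omega_-$ is unitary on $\tilde\HH_\Sigma$.
\item[3)] We do not treat excited bound states in the absence of an infrared cutoff, ions with the singular form factor $\nu=0$, or minimal coupling.
\end{itemize}

\subsection{Soft Photons at Late Times}

Let
\[
\sigma_j=2^{-j},\qquad R_j=\sigma_j^{-1-\nu/2}.
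\]
Thus $R_j$ is much longer than the wavelength $1/\sigma_j$, while $R_j\sigma_j^{1+\nu}=\sigma_j^{\nu/2}$ is summable. Choose a real $\zeta\in C_0^\infty((1/2,2))$ such that the functions $\zeta_l(\omega)=\zeta(\omega/\sigma_l)$ satisfy $\sum_{l\in\mathbb Z}\zeta_l^2=1$ on $(0,\infty)$. For a large integer $j_0$, define on $\h$
\[
Q=\sum_{l\ge j_0}\zeta_l\,\one(r\ge R_l)\,\zeta_l,\qquad0\le Q\le1.
\]

\begin{lemma}\label{lm:soft}
Let $\delta=\sigma_{j_0}/4$. In every fiber, and for every $\psi\in\Ran\chi_\Sigma$,
\[
\limsup_{T\to\infty}\big\|(1-1\otimes\Gamma(Q))\uG_\delta\psi_T\big\|\le C\sigma_{j_0}^{\nu/2}\|\psi\|.
\]
\end{lemma}

\begin{proof}
By density we may assume $\psi\in D(N^{1/2})$ and $\|\psi\|=1$. We have $\sum_{l\ge j_0}\zeta_l^2=1$ for $0<\omega\le2\delta$. By \eqref{A2}, the square of the norm in question is at most
\[
\sum_{l\ge j_0}\|\one(r<R_l)\,b_l\,a\psi_T\|^2,\qquad b_l=\zeta_l\bar\theta_\delta.
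\]
Insert \eqref{in}. The contribution of $e^{-iTL}\sff a\psi$ tends to zero by \eqref{strong} and dominated convergence, since $\sum_l\|\zeta_la\psi\|^2<\infty$. By \eqref{symbol} and \eqref{B}, $\|b_lB\|+\|b_lG_{-s}\|\le C\sigma_l^{1+\nu}$. We use this for $s\le R_l/c$, and Lemma~\ref{lm:G} for $s>R_l/c$. The other two terms of \eqref{in} then contribute at most
\[
C\sigma_l^{1+\nu}(1+R_l)+CR_l^{-\nu}\le C\sigma_l^{\nu/2}
\]
to the $l$-th norm. Sum the squares.
\end{proof}

\subsection{A Cook Estimate Uniform in the Photon Number}

In this subsection we assume (H2). A prime marks operators on the second factor of $\tilde\K=\K\otimes\F$. We decompose $\HH\otimes\F=L^2(\R^3,\rd\Pi;\tilde\K)$ with respect to the total momentum of both factors. With $\bq=\Pi-P_f'$, the fiber of $\tilde H$ is $H(\bq)+H_f'$.

Fix a function $w\in C_0^\infty(\R^3\times\R;[0,1])$ supported in $\{(q,e):E(q)+|e|<\Sigma\}$. For large $j$ define
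\[
U_j(t)=e^{-it(E_{\sigma_j}(\bq)+H_f')}\,P_{\sigma_j}(\bq)\,w(\bq,H_f').
\]
This is the evolution of a cutoff ground state together with free photons. To merge the two factors, let
\[
\vartheta_j=\theta_{\sigma_j/2}\,(1-\theta_{1/\sigma_j}),\qquad p_j=\vartheta_j\,\one(|r|\le cR_j)\,\vartheta_j,\qquad J_j=J(p_j),
\]
where $J(p):\tilde\K\to\K$ is the contraction defined in Appendix~\ref{app:A}. The function $\vartheta_j$ equals one on $[\sigma_j,1/\sigma_j]$, and $p_j\to1$ strongly on $\h$. Finally let
\[
W_j=e^{iR_jH}J_jU_j(R_j).
\]

\begin{prop}\label{prop:cook}
Let $j_0$ be large. In any fiber, let $\xi=(1\otimes\Gamma(Q))\xi^0$ with $\xi^0\in\tilde\K$. Then, for all $j>j_0$,
\[
\|W_j\xi-J_{j_0}U_{j_0}(0)\xi\|\le C\sigma_{j_0}^{\nu/2}\,\|(H_f'+1)^{1/2}\xi^0\|,
\]
where $C$ is independent of $\Pi$, $j_0$, $j$ and $\xi^0$.
\end{prop}

\begin{proof}
Assume $\|(H_f'+1)^{1/2}\xi^0\|=1$. Because of the factor $w$, we may restrict $\Pi$ to a bounded set. Put $t_{j_0}=0$, and $t_j=R_j$ for $j>j_0$. Fix $j\ge j_0$ and $t\in[t_j,t_{j+1}]$, and write
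\[
\sigma=\sigma_j,\quad J=J_j,\quad\xi_t=U_j(t)\xi,\quad Z=1+H_f+H_f',\quad F_x^>=\theta_\sigma F_x,\quad F_x^<=F_x-F_x^>.
\]
A quantity is $O(\sigma^\infty)$ if it is at most $C_n\sigma^n$ for every $n$. By Lemma~\ref{lm:basic},
\begin{equation}\label{moments}
\|\jx^nZ^n\xi_t\|\le C_n.
\end{equation}

\medskip\noindent{\it Step 1. The free photons stay away from the atom.} By \eqref{A1},
\[
a'\xi_t=\sum_{l\ge j_0}Y\zeta_lu_l,\qquad u_l=\one(r\ge R_l)\,\zeta_l\,(1\otimes\Gamma(Q))\,a'\xi^0,\qquad\|u_l\|\le(2/\sigma_l)^{1/2},
\]
where $Y$ is multiplication by
\[
Y(k)=e^{-it(E_\sigma(\bq-k)+|k|+H_f')}P_\sigma(\bq-k)\,w(\bq-k,H_f'+|k|).
\]
Let $\lambda=\min(\sigma_j,\sigma_l)$ and $R=\max(R_j,R_l)=\lambda^{-1-\nu/2}$. Suppose $b(k)$ satisfies $|\partial_\omega^ib|\le C_i\lambda^{-i}$ on $\supp\zeta_l$. We claim that
\begin{equation}\label{far}
\|\one(r\le4cR)\,bY\zeta_lu_l\|=O(\lambda^\infty).
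\end{equation}
Fix $\hat k$ and the values $q$ and $e$ of $\bq$ and $H_f'$. In the variable $r$, the operator $bY\zeta_l$ is convolution with
\[
\mathcal Y(\rho)=\frac{e^{-ite}}{2\pi}\int e^{i\Theta(\omega)}\,b\,\zeta_l\,P_\sigma(q-\omega\hat k)\,w(q-\omega\hat k,e+\omega)\,\rd\omega,
\]
where $\Theta(\omega)=(\rho-t)\omega-tE_\sigma(q-\omega\hat k)$. Only $\rho\le4cR-R_l$ enters \eqref{far}. We have $(1-\beta)t+R_l\ge8cR$, because $t\ge R_j$ if $j>j_0$, and $R=R_l$ if $j=j_0$. Also $t\le4R$. Proposition~\ref{prop:gs} i) now gives
\[
-\Theta'\ge d:=(1-\beta)t-\rho\ge4cR,\qquad|\Theta^{(i)}|\le C_i\,d\,\lambda^{1-i}\quad(i\ge2).
\]
The $i$-th derivative of the amplitude is $O(\lambda^{-i})$. Repeated integration by parts yields $\|\mathcal Y(\rho)\|\le C_n(\lambda d)^{-n}$. Since $\lambda R=\lambda^{-\nu/2}$, integration over $\rho$ and Young's inequality prove \eqref{far}.

\medskip\noindent{\it Step 2. Separation of the two factors.} Let $p\in\{p_j,p_{j+1}\}$, and let $b$ be a monomial of degree at most two in $k_1,k_2,k_3,|k|$. Then
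\begin{equation}\label{sep}
\|p\,b\,a'\xi_t\|+\|(1-p)\,b\,a\xi_t\|=O(\sigma^\infty),\qquad\|(1-p)F_x^>\|\le C_n\jx^{n+1}\sigma^{n\nu/2}.
\end{equation}
The first term is bounded by summing \eqref{far} over $l$, with $\vartheta b$ in place of $b$; note that $cR_{j+1}\le4cR$. For the other two, write
\[
1-p_j=(1-\vartheta_j^2)+\vartheta_j\one(|r|>cR_j)\vartheta_j,
\]
and similarly for $p_{j+1}$. The functions $ba\gamma_\sigma$ and $F_x^>$ vanish for $\omega<\sigma$ and decay rapidly, so the first summand gives $O(\sigma^\infty)$. By Proposition~\ref{prop:gs} ii) and \eqref{symbol},
\[
\|r^n\vartheta_jba\gamma_\sigma\|\le C_n\sigma^{-n},\qquad\|r^n\vartheta_jF_x^>\|\le C_n\jx^{n+1}\sigma^{-n}.
\]
Since $(\sigma R_j)^{-n}=\sigma^{n\nu/2}$, this bounds the second summand. For fixed momenta of the free photons, $\xi_t$ is a multiple of $\gamma_\sigma(\bq)$. Thus \eqref{sep} follows.

\medskip\noindent{\it Step 3. The kinetic terms.} Call $u\in\h\otimes\tilde\K$ {\it negligible} if it is supported in the shell $\sigma/4\le|k|\le4/\sigma$ and $\|Z^nu\|=O(\sigma^\infty)$ for every $n$. The operator $J$ changes the momenta only of photons in this shell, and it keeps them there. If $Z\le z$, there are at most $4z/\sigma$ such photons. So $J$ maps $\Ran\one(Z\le z)$ into $\Ran\one(H_f\le17z/\sigma^2)$. A dyadic decomposition in $Z$ gives
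\begin{equation}\label{Jbound}
\|(H_f+1)^2JZ^{-3}\|\le C\sigma^{-4}.
\end{equation}
Together with \eqref{A1}, this shows that
\begin{equation}\label{negl}
\|(H_f+1)\,a^*Ju\|=O(\sigma^\infty)\qquad\text{for negligible }u.
\end{equation}

Let $p=p_j$ and $b_1,b_2\in\{1,k_1,k_2,k_3,|k|\}$. The vector $u=[b_1,p]\,b_2\,(a-a')\xi_t$ is supported in the shell. By \eqref{sep} and $[b_1,p]=-[b_1,1-p]$, its norm is $O(\sigma^\infty)$. By \eqref{moments}, $\|Z^{2n}u\|\le C_n\sigma^{-3}$. Since $\|Z^nu\|^2\le\|u\|\,\|Z^{2n}u\|$, it is negligible.

Put $D_b=a^*J[b,p](a-a')$, $v=\Pi-P_f$ and $\tilde v=\Pi-P_f-P_f'$. By \eqref{A3},
\[
H_fJ-J(H_f+H_f')=D_{|k|},\qquad v_i^2J-J\tilde v_i^2=-v_iD_{k_i}-D_{k_i}\tilde v_i.
\]
Moreover,
\[
D_{k_i}\tilde v_i=a^*J\big(\tilde v_i[k_i,p]-[k_i,p]k_i\big)(a-a').
\]
We have $|v_i|\le C(H_f+1)$ and $|\tilde v_i|\le CZ$. By \eqref{negl}, all these terms are $O(\sigma^\infty)$ when applied to $\xi_t$.

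\medskip\noindent{\it Step 4. The interaction.} Let $y_x=(1-p)F_x^>$. By \eqref{A4},
\[
\phi(F_x)J-J\phi(F_x^>)=\phi(F_x^<)J+a^*(y_x)J+J\big(a'(y_x)-a(y_x)\big).
\]
The function $y_x$ vanishes for $|k|<\sigma/2$. By \eqref{field}, \eqref{moments}, \eqref{sep} and \eqref{Jbound}, the terms containing it are $O(\sigma^\infty)$ on $\xi_t$. For the first term, \eqref{field}, \eqref{A4} and \eqref{sep} give
\[
\|\phi(F_x^<)J\xi_t\|\le\|F^<\xi_t\|+2\|a(F_x^<)\xi_t\|+2\|a'(F_x^<)\xi_t\|+O(\sigma^\infty).
\]
The first two norms on the right are $O(\sigma^{1+\nu})$ by \eqref{softgs}. For the third, let $\tilde\zeta_l=\zeta_{l-1}^2+\zeta_l^2+\zeta_{l+1}^2$, which equals one on $\supp\zeta_l$. Then
\[
a'(F_x^<)\xi_t=\sum_{l\ge\max(j_0,j-1)}(\tilde\zeta_lF^<)^*\,Y\zeta_lu_l.
\]
In the $l$-th term insert $\one(r\le4cR)+\one(r>4cR)$ to the left of $Y$, with $\lambda$ and $R$ as in Step 1. The first part is $O(\lambda^\infty)$ by \eqref{far}. So is the second, because
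\[
\|\one(r>4cR)\tilde\zeta_lF_x^<\|\le C_n\jx^{n+1}\lambda^{n\nu/2},\qquad\|\jx^{n+1}Y\|\le C_n.
\]
The sum over $l$ is $O(\sigma^\infty)$.

Since $\Hato$ commutes with $J$, Steps 3 and 4 give
\begin{equation}\label{der}
\Big\|\frac{\rd}{\rd t}e^{itH}J\xi_t\Big\|=\big\|\big(HJ-J(H_\sigma(\bq)+H_f')\big)\xi_t\big\|\le C\sigma^{1+\nu}.
\end{equation}
Here $J\xi_t\in D(H)$ by \eqref{moments} and \eqref{Jbound}.

\medskip\noindent{\it Step 5. Change of scale.} Let $t=t_{j+1}$. By Proposition~\ref{prop:gs} iii),
\[
\|U_{j+1}(t)-U_j(t)\|\le C(t\sigma^{1+\nu}+\sigma^\nu)\le C\sigma^{\nu/2}.
\]
As in Step 3, \eqref{sep} shows that $(p_{j+1}-p_j)(a-a')\xi_t$ is negligible. The bound \eqref{negl} holds for $J(p)$ whenever $p$ is a convex combination of $p_j$ and $p_{j+1}$. So \eqref{A5} gives $\|(J_{j+1}-J_j)\xi_t\|=O(\sigma^\infty)$. Integrating \eqref{der} over $[t_j,t_{j+1}]$, we conclude that
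\[
\big\|e^{it_{j+1}H}J_{j+1}U_{j+1}(t_{j+1})\xi-e^{it_jH}J_jU_j(t_j)\xi\big\|\le C\sigma_j^{\nu/2}.
\]
Summing over $j$ proves the proposition.
\end{proof}

We now let $W_j$ act fiberwise, as a contraction from $\HH\otimes\F$ to $\HH$.

\begin{lemma}\label{lm:ident}
If $\Psi\in\Ran\one(H<\Sigma)$ is orthogonal to $\Ran\Omega_+$, then $\langle\Psi,W_j\Xi\rangle\to0$ for every $\Xi\in\HH\otimes\F$.
\end{lemma}

\begin{proof}
Let $t=R_j$. By Proposition~\ref{prop:gs} iii), $\|U_j(t)-e^{-it\tilde H}P(\bq)w(\bq,H_f')\|\to0$. The range of $P(\bq)w(\bq,H_f')$ lies in $\tilde\HH_\Sigma$. So it suffices to prove $\langle\Psi_t,J_j\Xi_t\rangle\to0$ for admissible $\Xi$, where $\Xi_t=e^{-it\tilde H}\Xi$.

Let $I$ be the scattering identification of Appendix~\ref{app:A}. By Theorem~\ref{thm:wave}, $\langle\Psi_t,I\Xi_t\rangle\to\langle\Psi,\Omega_+\Xi\rangle=0$. Let $\Xi_t^{(l)}=\one(N\le l)\Xi_t$, with $N$ acting on the first factor. Replacing $\Xi_t$ by $\Xi_t^{(l)}$ changes both scalar products by an amount that tends to zero as $l\to\infty$, uniformly in $t$. For the one containing $I$, this holds because $a(h_{n,t})\cdots a(h_{1,t})\Psi_t$ is bounded. Telescoping the tensor products gives, with $a$ and $a'$ acting fiberwise,
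\[
\|(J_j-I)\Xi_t^{(l)}\|\le C_{n,l}\big(\|(1-p_j)a\,\Xi_t^{(l)}\|+\|p_ja'\,\Xi_t\|\big).
\]
Since $\Xi_t=e^{-it(E(\bq)+H_f')}\Xi$, the first norm on the right equals $\|(1-p_j)a\,\Xi_0^{(l)}\|$, which tends to zero. For the second, $a'\Xi_t=e^{-itH_f'}e^{-itL}\sff\,a'\Xi$, where $L$ and $\sff$ are taken at $q=\bq$. For large $j$, $\vartheta_j=1$ on the supports of the $h_i$. So this norm tends to zero by \eqref{strong} and dominated convergence.
\end{proof}

\subsection{Asymptotic Completeness}

\begin{proof}[Proof of Theorem~\ref{thm:AC}]
Suppose that
\[
\mathcal M=\Ran\one(H<\Sigma)\ominus\Ran\Omega_+\ne\{0\}.
\]
This space reduces $H$. Let $E_*<\Sigma$ be the bottom of the spectrum of $H$ on $\mathcal M$. For $0<2\delta<\Sigma-E_*$, put $\mathcal M_\delta=\one(H\le E_*+\delta)\mathcal M\ne\{0\}$. We claim that, for $h\in\h_0$,
\begin{equation}\label{min}
a_+(h)\mathcal M_\delta\subset\mathcal M_\delta,\qquad\text{and}\qquad a_+(h)\mathcal M_\delta=\{0\}\ \text{ if }\ \omega_-(h)>\delta.
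\end{equation}
By linearity we may assume $\omega_+(h)-\omega_-(h)\le\delta$. Let $\Psi\in\mathcal M_\delta$, and let $\Phi$ be the projection of $a_+(h)\Psi$ onto $\Ran\Omega_+$. Both $a_+(h)\Psi$ and $\Phi$ have energy at most $E_*+\delta-\omega_-(h)$. By Theorem~\ref{thm:wave} iv), $a_+^*(h)\Phi\in\Ran\Omega_+$. Hence $\|\Phi\|^2=\langle a_+^*(h)\Phi,\Psi\rangle=0$, and $a_+(h)\Psi\in\mathcal M$. The second part of \eqref{min} follows from the definition of $E_*$.

\medskip\noindent{\it Case c).} Let $\kappa_e=\kappa_n=0$ for $|k|<s_0$, and take $\delta<s_0$. The operator $N_0=\dG(\one(|k|<s_0))$ commutes with every $H(\Pi)$. Its unitary group preserves $\HH_{\rm b}$ and $\Ran\Omega_+$, and hence $\mathcal M_\delta$. Choose $0\ne\Psi\in\mathcal M_\delta$ with $N_0\Psi=n\Psi$ and $n$ minimal. If $h$ vanishes for $|k|\ge s_0$, then $a_+(h)\Psi=a(h)\Psi$, which is zero by \eqref{min} and minimality. By \eqref{min} again, $a_+(h)\Psi=0$ for all $h\in\h_0$. Theorem~\ref{thm:wave} ii) gives $\Psi\in\HH_{\rm b}\subset\Ran\Omega_+$, a contradiction.

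\medskip\noindent{\it Case b).} Fix $\Sigma'\in(E_*,\Sigma)$, and choose $w$ equal to one on the compact set $\{E(q)+|e|\le\Sigma'\}$. Let $K$ be given by Proposition~\ref{prop:compact} with $\eta=1/8$. Below, $o(1)$ refers to $j_0\to\infty$ with $w$ and $K$ fixed.

Let $\delta=\sigma_{j_0}/4$, and pick a unit vector $\Psi\in\mathcal M_\delta$. By \eqref{min} and Theorem~\ref{thm:wave} ii), almost every $\Psi(\Pi)$ is a $\delta$-vacuum. By Proposition~\ref{prop:compact}, Lemma~\ref{lm:soft} and Fatou's lemma, there is a time $T$ such that
\[
\Xi^0=\uG_\delta\Psi_T,\qquad\Xi=(1\otimes\Gamma(Q))\Xi^0
\]
satisfy
\begin{equation}\label{choice}
\|(1-K\otimes1)\Xi^0\|\le\tfrac14,\qquad\|\Xi-\Xi^0\|=o(1).
\end{equation}
Also $\|(H_f'+1)^{1/2}\Xi^0\|\le C$. Since $\Psi_T\in\mathcal M$, Proposition~\ref{prop:cook} and Lemma~\ref{lm:ident} give
\begin{equation}\label{upper}
|\langle\Psi_T,J_{j_0}U_{j_0}(0)\Xi\rangle|\le C\sigma_{j_0}^{\nu/2}.
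\end{equation}
We show that the left side is at least $1/2-o(1)$.

First we prove that the first factor of $\Xi^0$ is close to a ground state. The map $\uG_\delta$ intertwines the field energy and momentum exactly, and
\[
\uG_\delta\phi(F_x)=\big(\phi(\theta_\delta F_x)+\phi'(\bar\theta_\delta F_x)\big)\uG_\delta.
\]
By \eqref{symbol} and \eqref{field}, $\|(\tilde H-E_*)\Xi^0\|\le C\delta^{1/2}$. Hence
\begin{equation}\label{window}
\|\one(|\tilde H-E_*|>\delta^{1/4})\Xi^0\|=o(1).
\end{equation}
Next,
\begin{equation}\label{cont}
\sup_{E(q)\le\Sigma',\ \lambda\le E_*}\big\|\one(|H(q)-\lambda|\le\delta^{1/4})\,(1-P(q))\,K\big\|=o(1).
\end{equation}
To see this, note that only bounded $\lambda$ matter, and consider a sequence with $\delta\to0$, $q\to q_*$ and $\lambda\to\lambda_*$. Let $u\in C_0(\R;[0,1])$ equal one near $\lambda_*$. By norm continuity, the upper limit along the sequence is at most $\|u(H(q_*))(1-P(q_*))K\|$. By (H2), $\lambda_*$ is not an eigenvalue of $H(q_*)$ on $\Ran(1-P(q_*))$. Since $K$ is compact, this norm tends to zero as $\supp u$ shrinks to $\lambda_*$. This proves \eqref{cont}.

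For small $\delta$, $w(\bq,H_f')=1$ on $\Ran\one(|\tilde H-E_*|\le\delta^{1/4})$. Combining \eqref{choice}, \eqref{window} and \eqref{cont}, we get $\|(1-P(\bq)w(\bq,H_f'))\Xi^0\|\le1/4+o(1)$. By Proposition~\ref{prop:gs} iii) and \eqref{choice},
\begin{equation}\label{ground}
\|U_{j_0}(0)\Xi-\Xi^0\|\le\tfrac14+o(1).
\end{equation}

Finally let $p=p_{j_0}$. On $\supp\vartheta_{j_0}$ we have $\theta_\delta=1$ and $\bar\theta_\delta=0$. Therefore
\[
J_{j_0}\uG_\delta=\Gamma(p+\bar\theta_\delta)\ge\Gamma(p+\bar\theta_\delta^2)=\uG_\delta^*(\Gamma(p)\otimes1)\uG_\delta.
\]
Since $\Gamma(p_j)\to1$ strongly and $K$ is compact, $\|(1-\Gamma(p))K\|=o(1)$. With \eqref{choice},
\[
\langle\Psi_T,J_{j_0}\Xi^0\rangle\ge\langle\Xi^0,(\Gamma(p)\otimes1)\Xi^0\rangle\ge\tfrac34-o(1).
\]
By \eqref{ground}, the left side of \eqref{upper} is at least $1/2-o(1)$. For large $j_0$ this contradicts \eqref{upper}. Hence $\mathcal M=\{0\}$.
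\end{proof}

\appendix

\section{Fock Space and Second Quantization}\label{app:A}

For an operator $b$ between one-particle spaces, $\Gamma(b)$ acts as $b^{\otimes n}$ on $n$-photon vectors. For $b$ on $\h$, $\dG(b)$ acts as the sum of $b$ over the $n$ variables, and $N=\dG(1)$. The adjoint of $a$ is $a^*u=\int\rd k\,a^*(k)u(k)$. If $u$ is supported in $S\subset\R^3$, then
\begin{equation}\label{A1}
\begin{gathered}
\|b\,a\psi\|^2=\langle\psi,\dG(b^*b)\psi\rangle,\qquad a\,\Gamma(b)=(b\otimes\Gamma(b))\,a,\\
\|a^*u\|\le\|(\dG(\one_S)+1)^{1/2}u\|.
\end{gathered}
\end{equation}
For $0\le b\le1$ we have $(1-\Gamma(b))^2\le1-\Gamma(b)\le\dG(1-b)$, so
\begin{equation}\label{A2}
\|(1-\Gamma(b))\psi\|\le\|(1-b)^{1/2}a\psi\|.
\end{equation}

We identify $\F\otimes\F$ with the Fock space over $\h\oplus\h$. The scattering identification $I$ is the second quantization of $(h,h')\mapsto h+h'$. It satisfies
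\[
I(\psi\otimes a^*(h_1)\cdots a^*(h_n)\Omega)=a^*(h_1)\cdots a^*(h_n)\psi.
\]
For $0\le p\le1$, let $J(p)$ be the second quantization of $(h,h')\mapsto ph+(1-p)h'$. It is a contraction because $p^2+(1-p)^2\le1$. From \eqref{A1} and its adjoint, with $J=J(p)$,
\begin{gather}
\dG(b)J-J(\dG(b)+\dG'(b))=a^*J\,[b,p]\,(a-a'),\label{A3}\\
a(h)J=J\big(a(ph)+a'((1-p)h)\big),\qquad Ja^*(h)=a^*(ph)J.\label{A4}
\end{gather}
For a second operator $0\le\tilde p\le1$, the Leibniz rule gives
\begin{equation}\label{A5}
J(\tilde p)-J(p)=\int_0^1a^*J\big(p+\tau(\tilde p-p)\big)\,(\tilde p-p)(a-a')\,\rd\tau.
\end{equation}

\section{Bounds on the Interaction and Localization}\label{app:B}

We use the standard inequalities
\begin{equation}\label{field}
\begin{gathered}
\|a^\sharp(h)\psi\|\le\|(1+\omega^{-1})^{1/2}h\|\,\|(H_f+1)^{1/2}\psi\|,\\
\|\phi(h)\psi\|\le\|h\|\,\|\psi\|+2\|a(h)\psi\|.
\end{gathered}
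\end{equation}
When $h$ depends on $x$, they are applied for each fixed $x$.

\begin{proof}[Proof of Lemma~\ref{lm:basic} ii)]
These bounds are known \cite{BFS,Gr,FGS1}; we recall the arguments to show that they are uniform. By the Cauchy--Schwarz inequality, the two weights can be treated separately.

By the definition of $\Sigma_{\rm ion}$ and IMS localization in $x$, there is $V_0\in C_0^\infty(\R^3)$ with $\inf\spec(H_{g_0}+V_0(x))>\Sigma_1$. By continuity in $q$ and \eqref{close}, there is $\Sigma_2>\Sigma_1$ such that $H^\sharp:=H+V_0\ge\Sigma_2$ for all $q$ and all $(g,\sigma)$ near $(g_0,0)$. For $u\in C_0^\infty((-\infty,\Sigma_2))$ we have $u(H^\sharp)=0$, so
\[
u(H)=\int\rd\mu_u(z)\,(H^\sharp-z)^{-1}V_0\,(H-z)^{-1}.
\]
Commutators of $H^\sharp$ with powers of $\jx$ involve only $\nabla_x$, which is relatively bounded, uniformly in the parameters. Hence $\|\jx^n(H^\sharp-z)^{-1}\jx^{-n}\|\le C_n|\operatorname{Im}z|^{-n-1}$ on $\supp\mu_u$, and $\|\jx^nu(H)\|\le C_n$.

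Let $\mathcal R=(H-E_-+1)^{-1}$. The operator $H_f\mathcal R$ is uniformly bounded. The iterated commutators of $H_f$ with $H$ are linear in $a^\sharp(\omega^lF_x)$, so they are uniformly $H$-bounded. Thus $H_f\operatorname{ad}_{H_f}^l(\mathcal R)$ is uniformly bounded, and
\[
H_f^{n+1}\mathcal R=\sum_{l=0}^n\binom nl H_f\operatorname{ad}_{H_f}^l(\mathcal R)\,H_f^{n-l}.
\]
By induction, $\|H_f^n\mathcal R^n\|\le C_n$.
\end{proof}

\begin{lemma}\label{lm:local}
Let $b(\omega)$ be a bounded operator-valued function with $n$ bounded continuous derivatives. If $S,S'\subset\R$ are Borel sets at distance at least $d>0$, then
\[
\|\one_S(r)\,b\,\one_{S'}(r)\|\le C_n\,d^{-n}\sup_\omega\|b^{(n)}(\omega)\|.
\]
\end{lemma}

\begin{proof}
Let $\ph$ be a Schwartz function with integral one, whose Fourier transform is supported in $(-1,1)$ and is constant near zero. Let $b_d$ be the convolution of $b$ with $d\,\ph(d\,\cdot)$. The higher moments of $\ph$ vanish, so Taylor's formula gives $\|b-b_d\|\le C_nd^{-n}\sup\|b^{(n)}\|$. The operator $b_d$ shifts $r$ by less than $d$, so $\one_S(r)b_d\one_{S'}(r)=0$.
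\end{proof}

\end{document}
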